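\documentclass{article}
\usepackage[margin=1.125in]{geometry}
\usepackage[small]{caption}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\pole}{\mathrm{pole}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{List recovery from dense lists, and binary codes past the $\eps^3$ barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
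\maketitle

\begin{abstract}
We construct explicit binary codes of rate $\Omega(\eps^3\log(1/\eps))$ that can be list decoded from a $1/2-\eps$ fraction of errors in deterministic polynomial time, with constant list size. Since the work of Guruswami and Rudra (2006), the best rate known with a polynomial-time decoder has been $\Theta(\eps^3)$, which is the order of both the Zyablov and the Blokh--Zyablov bounds.

The main ingredient is a list recoverable code of rate $\Omega(\eps)$ over a constant-size alphabet $\Sigma$. It can be recovered from agreement $\eps$ when the input lists are short, and from constant agreement when they have size $|\Sigma|^{1-O(1/\log(1/\eps))}$. This lets us concatenate with an inner code whose rate exceeds capacity by an unbounded factor. We also obtain explicit binary codes of rate $\Omega(\eps^2\log(1/\eps))$ for a $1-\eps$ fraction of erasures, and codes of optimal rate $\Omega(\eps)$ for a $1-\eps$ fraction of errors over alphabets of size $\mathrm{poly}(1/\eps)$. Reaching the optimal binary rate $\Theta(\eps^2)$ in polynomial time remains open.
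\end{abstract}

\section{Introduction}

A code is \emph{list decodable} if every received word is close to only a few codewords. Over large alphabets, we know how to list decode efficiently at the best possible rate~\cite{GR08}. Hemenway and Wootters~\cite{HW15} asked whether expander-based codes can do so in linear time, and near-linear time is now known~\cite{ST25}. In all of these results the alphabet grows as the gap to capacity shrinks. Over the binary alphabet the problem is open even for polynomial time; see the survey~\cite{KR26}.

The usual benchmark is the high-noise regime, in which a $1/2-\eps$ fraction of the bits are flipped. Random codes tolerate this at rate $\Theta(\eps^2)$, which is optimal. Polynomial-time decoding was achieved at rate $\Omega(\eps^4)$ in~\cite{GHSZ02} and at rate $\Omega(\eps^3)$ in~\cite{GR08}. To the best of our knowledge, later work has improved only the constant factor, even when the construction may be randomized. Figure~\ref{fig:lit} summarizes the situation. In this work we go past $\eps^3$ by an unbounded factor.

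\subsection{List recovery}\label{ssec:lr}

The exponent $3$ has a simple explanation. Concatenate an outer code over an alphabet $\Sigma$ with a binary inner code of length $b$. Decoding each block gives a list of candidate symbols, and we must find the outer codewords that pass through many of the lists. This task is called \emph{list recovery}. The adversary has two natural strategies.
\begin{itemize}
\item It can leave a $2\eps$ fraction of the blocks intact and randomize the others. This forces the outer code to have rate $O(\eps)$.
\item It can spread the errors evenly. Each block then reveals only about $\eps^2b$ bits. If the inner rate is $\kappa\eps^2$ for a large $\kappa$, the lists have size about $|\Sigma|^{1-\Theta(1/\kappa)}$.
\end{itemize}
To beat $\eps^3$ we need $\kappa\to\infty$. Thus we need a single outer code of rate about $\eps$ which handles both very low agreement and lists of size $|\Sigma|^{1-o(1)}$.

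The standard algebraic tools stop well short of this. For a code of rate $R$ over $\Sigma=\F_q^s$, multivariate interpolation~\cite{PV05,GR08,GP08} handles lists of size about $R^{-s}$. The degree of a long algebraic geometry code is taken above the genus, which makes the relevant $R$ at least about $q^{-1/2}$. So these methods reach only $|\Sigma|^{1/2}$. Our codes have rate $\Omega(q^{-1/2})$ and handle lists of size $(cq)^s$, for an absolute constant $c>0$. In other words, the decoder needs only $O(1)$ bits of information per field element, instead of $\frac12\log q$.

\subsection{Algebraic geometry codes}

Our outer codes are subcodes of the folded codes of Guruswami and Xing~\cite{GX12} on the Garcia--Stichtenoth tower~\cite{GS96}. The decoder uses the \emph{hidden derivatives} that Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ26} introduced to decode Reed--Solomon codes up to capacity; see also~\cite{Jer26,HKS26}. Their idea is to interpolate a polynomial that involves derivatives of the message, although these are never transmitted, and to control them through a backward Taylor expansion. The local conditions in Section~\ref{ssec:interp} are theirs.

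On the tower, each derivative raises the degree by about twice the genus, so we can afford about $\sqrt q$ derivatives. We show that they gain a factor $\Omega(\sqrt q)$ per field element in the size of the lists. This multiplies the factor $\Omega(\sqrt q)$ that comes from the low rate. Our improvement depends on losing only a constant factor in this count, and on doing so uniformly in the agreement.

The interpolated equation can have exponentially many solutions, because the characteristic is constant. To cut them down, we constrain the Taylor coefficients of the message at a fixed set of places. The constraints are a variant of the evasive sets of~\cite{DL12,DKL14,GWX16}. They leave a constant number of candidates at each place, and the expander codes of~\cite{HW15} join these candidates together.

\subsection{Our contributions}

\begin{enumerate}
\item \textbf{Binary codes past the $\eps^3$ barrier.} Theorem~\ref{thm:binary} gives explicit binary codes of rate $\Omega(\eps^3\log(1/\eps))$ that are list decodable from a $1/2-\eps$ fraction of errors. The decoder is deterministic, the exponent of its running time does not depend on $\eps$, and the list size does not depend on the block length.
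\item \textbf{List recovery from dense lists.} Corollary~\ref{cor:dense} gives one code of rate $\Omega(q^{-1/2})$ over $\F_q^s$ that, for every $\alpha$, is efficiently recoverable from agreement $\alpha$ with lists of size $\alpha\cdot\Omega(\alpha^2q)^s$.
\item \textbf{Erasures and larger alphabets.} For a $1-\eps$ fraction of erasures, we get explicit binary codes of rate $\Omega(\eps^2\log(1/\eps))$ with constant list size. This passes the $\eps^2$ barrier for explicit codes identified in~\cite{Gur03}. (Much better rates are known when $\eps$ is polynomially small in the message length~\cite{BDT20}; here $\eps$ is a constant.) For a $1-\eps$ fraction of errors, we get rate $\Omega_\delta(\eps)$ over an alphabet of size $O(\eps^{-4-\delta})$. For comparison, \cite{GP08} obtains rate $\Omega(\eps/\log(1/\eps))$ over an alphabet of size $2^{O(\log^2(1/\eps))}$.
\end{enumerate}
Our gain in the binary case is logarithmic. We do not improve the exponent $3$, and our algorithms do not run in linear time.

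\begin{figure}
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Source & Rate & Decoding time & Explicit\\
\hline\hline
Random code (optimal) & $\Theta(\eps^2)$ & exponential & no\\
\hline\hline
Concatenated Reed--Solomon codes~\cite{GHSZ02} & $\Theta(\eps^4)$ & polynomial & yes\\
Ta-Shma's codes~\cite{TS17,RR23} & $\eps^{4+o(1)}$ & polynomial & yes\\
Zyablov bound~\cite{GR08} & $\Theta(\eps^3)$ & polynomial & yes\\
Blokh--Zyablov bound~\cite{GR09} & $\Theta(\eps^3)$ & polynomial & yes\\
\hline\hline
This work & $\Omega(\eps^3\log(1/\eps))$ & polynomial & yes\\
\hline
\end{tabular}
\caption{Binary codes that are list decodable from a $1/2-\eps$ fraction of errors. Here $\eps>0$ is a small constant and the block length tends to infinity.}
\label{fig:lit}
\end{figure}

\section{Definitions and Notation}\label{sec:defs}

The rate of a code $\cC\subseteq\Sigma^N$ is $\log|\cC|/(N\log|\Sigma|)$. A family of codes is \emph{explicit} if it has unbounded block length and can be constructed and encoded in deterministic polynomial time. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless a subscript says otherwise. All of our algorithms are deterministic.

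\begin{definition}[List recoverability]
A code $\cC\subseteq\Sigma^N$ is \emph{$(\alpha,\ell,L)$-list recoverable} if, for all sets $S_1,\dots,S_N\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords $y$ satisfy $y_i\in S_i$ for at least $\alpha N$ indices $i$. A recovery algorithm must output all of these codewords.
\end{definition}

The case $\ell=1$ is list decoding from a $1-\alpha$ fraction of errors. We will use the following special case of the main result of Hemenway and Wootters. What matters to us is that the rate does not depend on $\ell$.

\begin{theorem}[\cite{HW15}]\label{thm:hw}
For every $\ell$ there are $q_0$ and $L$ such that, for all large block lengths, there is an explicit code of rate at least $1/2$ over an alphabet of size $q_0$ that is $(1,\ell,L)$-list recoverable in linear time.
\end{theorem}

(The codes of~\cite{HW15} have rate close to $1$, and their block lengths are the edge counts of Ramanujan graphs of a fixed degree. For the graphs of~\cite{LPS88} the ratio of consecutive lengths tends to $1$, so padding with a fixed symbol gives all large lengths.)

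\paragraph{The tower.} We refer to~\cite{Sti09} for background on function fields. Fix an odd prime $p$, let $q=p^2$, and let $\mu$ be a growing integer. Define $K=\F_q(x_1,\dots,x_\mu)$ by
\begin{equation}\label{eq:tower}
x_{i+1}^p+x_{i+1}=\frac{x_i^p}{x_i^{p-1}+1}.
\end{equation}
Throughout, we write
\[
x=x_1,\qquad \Omega_0=\{\xi\in\F_q:\xi^p+\xi=0\},\qquad r=p-1,\qquad g=p^\mu,\qquad n=rg.
\]

\begin{fact}[\cite{GS96}; see also {\cite[Section 7.4]{Sti09}}]\label{fact:tower}
The extension $K/\F_q(x)$ is separable of degree $p^{\mu-1}$. The field $K$ has constant field $\F_q$ and genus at most $g$. Further:
\begin{enumerate}
\item Each place $x=\xi$ with $\xi\in\F_q\setminus\Omega_0$ splits completely. We call the resulting $n$ rational places the \emph{evaluation places}.
\item Only places over $\Omega_0\cup\{\infty\}$ ramify, and $x$ has a single, totally ramified pole $P_\infty$. A place $P$ with ramification index $e_P$ has different exponent $2(e_P-1)$.
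\end{enumerate}
\end{fact}

Let $\cL(k)$ be the space of functions that have a pole of order at most $k$ at $P_\infty$ and no other poles. By Riemann's inequality, $\dim\cL(k)\ge k+1-g$ for every integer $k$.

Let $\lambda$ generate $\F_p^*$. The substitution $x_i\mapsto\lambda x_i$ preserves~\eqref{eq:tower}, so it defines an automorphism $\sigma$ of $K$ of order $r$. It fixes $P_\infty$, and it permutes the evaluation places in orbits of size $r$. Let $\partial=d/dx$. Then
\[
\partial^p=0,\qquad \partial\sigma=\lambda\sigma\partial,\qquad K=K^p\oplus xK^p\oplus\dots\oplus x^{p-1}K^p.
\]
Finally, let $h=(x^p+x)^2$. This function lies in $\cL(2g)$ and is nonzero at every evaluation place.

\begin{lemma}\label{lem:deriv}
Let $f\in\cL(k)$.
\begin{enumerate}
\item For every $j\ge0$, we have $h^j\partial^jf\in\cL(k+2jg)$.
\item Let $P$ be an evaluation place, $T=x-x(P)$, and $d<p$. Then
\[
\sum_{j=0}^d\frac{(-T)^j}{j!}\,\partial^jf\equiv f(P)\pmod{T^{d+1}}.
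\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact~\ref{fact:tower}, $dx$ has valuation $-2$ at $P_\infty$, valuation $2(e_P-1)$ at each place $P$ over $\Omega_0$, and valuation $0$ elsewhere. At a place over $\Omega_0$, the function $h$ has valuation $2e_P$. Hence $h\partial$ maps $\cL(k')$ into $\cL(k'+2g)$ for every $k'$. The first part follows by induction from
\[
h^{j+1}\partial^{j+1}f=h\,\partial(h^j\partial^jf)-j(\partial h)\,h^j\partial^jf,
\]
since $\partial h=2(x^p+x)\in\cL(g)$.

For the second part, $T$ is a local parameter at $P$, so we may expand $f$ in powers of $T$. The operator on the left multiplies $T^v$ by $\sum_{j\le d}(-1)^j\binom vj$. This is $1$ for $v=0$ and $0$ for $1\le v\le d$.
\end{proof}

\paragraph{Polynomials in the derivatives.} Let $\cI=\{0,\dots,r-1\}\times\{0,\dots,p-1\}$, and let $K[Z]$ be the polynomial ring in variables $Z_{ij}$, for $(i,j)\in\cI$. For $G\in K[Z]$ and $f\in K$, we write $G[f]\in K$ for the value of $G$ at $Z_{ij}=\partial^j\sigma^if$. For $B\subseteq\cI$, we write $Z_B$ for the variables indexed by $B$.

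\paragraph{Computation.} We say an algorithm is \emph{efficient} if it runs in time $O_p(n^{O(1)})$. An element of $K$ is \emph{small} if it is given as a quotient of two functions in $\cL(O_p(n))$. The operations that we apply to small elements are efficient and give small results; see Appendix~\ref{app:compute}. We also use a standard fact about elimination.

\begin{fact}[\cite{Dub90}, {\cite[Chapters 3 and 9]{CLO15}}]\label{fact:elim}
Let $J$ be an ideal over any field, generated by at most $D$ polynomials of degree at most $D$ in at most $D$ variables. Let $B$ be a nonempty set of variables. Suppose that the zero set of $J$ over the algebraic closure is empty or has dimension less than $|B|$. Then $J$ contains a nonzero polynomial of degree $O_D(1)$ in the variables of $B$ alone. A Gr\"obner basis computation finds one with $O_D(1)$ field operations.
\end{fact}

\section{Results and constructions}

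We first state the list recovery theorem and describe the codes behind it. In Section~\ref{ssec:binary} we use these codes as a black box to build binary codes.

\subsection{Codes that are list recoverable from dense lists}\label{ssec:construction}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $p$ be a prime and $q=p^2$. Let $s$ and $a$ be integers with $1\le s\le p/8$ and $4\le a\le p/16$, and put $R=a/p$. There is an explicit family of codes $\cC\subseteq(\F_q^s)^N$ of rate at least $R/20$ that are $(\alpha,\ell,O_p(1))$-list recoverable in time $O_p(N^{O(1)})$, simultaneously for all $\alpha$ and $\ell$ with
\begin{equation}\label{eq:main}
16R\le\alpha\le1\qquad\text{and}\qquad \ell\le\alpha\left(c\cdot\frac{\alpha}{R}\cdot(\alpha p)^{1-16R/\alpha}\right)^s.
\end{equation}
\end{theorem}

In~\eqref{eq:main}, the factor $\alpha/R$ is what ordinary multivariate interpolation gives, and the power of $\alpha p$ comes from the derivatives. We record two instantiations.

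\begin{corollary}\label{cor:dense}
There is an absolute constant $c_1>0$ with the following property. For every prime $p\ge67$ and every $s\le p/8$, there are explicit codes over $\F_q^s$ of rate at least $1/(5p)$ that are $(\alpha,\ell,O_p(1))$-list recoverable in time $O_p(N^{O(1)})$ whenever $0<\alpha\le1$ and $1\le\ell\le\alpha(c_1\alpha^2q)^s$.
\end{corollary}

\begin{proof}
Take $a=4$ and $c_1=\min\{c/256,\,64^{-2}\}$. The condition on $\ell$ forces $\alpha p\ge64$, that is, $\alpha\ge16R$. The function $y^{-64/y}$ is increasing for $y\ge64$, so $(\alpha p)^{-16R/\alpha}\ge1/64$. The quantity in parentheses in~\eqref{eq:main} is therefore at least $c\alpha^2q/256$.
\end{proof}

\begin{corollary}\label{cor:large}
For every $\delta\in(0,1)$ and every small enough $\eps>0$, there are explicit codes of rate $\Omega(\delta\eps)$ over an alphabet of size $O(\eps^{-4-\delta})$ that are list decodable from a $1-\eps$ fraction of errors in polynomial time, with constant list size.
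\end{corollary}

\begin{proof}
Choose $p$ so that $\eps p$ lies between $(c\eps)^{-1-\delta/2}$ and twice this number. Take $s=\ell=1$, $\alpha=\eps$ and $a=\lfloor\delta\eps p/64\rfloor$. Then $16R/\alpha\le\delta/4$ and $(\eps p)^{1-\delta/4}\ge1/(c\eps)$, so~\eqref{eq:main} holds.
\end{proof}

We now construct the codes of Theorem~\ref{thm:main}. Let $k=ag$ and $\rho=r^2/4$, and assume that $\mu$ is large. The construction involves two constants $\Delta,L_0=O_p(1)$, which are supplied by Lemmas~\ref{lem:relations} and~\ref{lem:evasive}. There are four ingredients.

\begin{enumerate}
\item \textbf{Folding.} For an evaluation place $P$, define $P^{(i)}$ by $f(P^{(i)})=(\sigma^if)(P)$. Cut each of the $g$ orbits into $\lfloor r/s\rfloor$ consecutive \emph{blocks} of the form $P^{(0)},\dots,P^{(s-1)}$, and discard the remainder. The folded word of $f\in\cL(k)$ has one symbol $(f(P^{(0)}),\dots,f(P^{(s-1)}))\in\F_q^s$ for each block. Its length $N=g\lfloor r/s\rfloor$ satisfies
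\begin{equation}\label{eq:length}
\tfrac78\,pg\le(p-s)g\le Ns\le n.
\end{equation}

\item \textbf{Anchors.} Let $e$ be the least prime with $e>p$ and $q^e\ge n^4$, and let $F=\F_{q^e}$. By Bertrand's postulate, $|F|=O_p(n^8)$. We fix $A=\lfloor(k-2g)/(rpe)\rfloor$ places of degree $e$, called \emph{anchors}, and identify their residue fields with $F$. The \emph{jet} of $f$ at an anchor $E$ is
\[
J_E(f)=\big((\partial^j\sigma^if)(E)\big)_{(i,j)\in\cI}\in F^{\cI}.
\]
Lemma~\ref{lem:anchors} in Appendix~\ref{app:compute} finds anchors for which the jets are well defined and the $\F_q$-linear map $f\mapsto(J_E(f))_E$ from $\cL(k)$ to $(F^\cI)^A$ is onto.

\item \textbf{A set of allowed jets.} Number the elements of $\cI$ from $1$ to $rp$. Let $w\mapsto(z_1(w),\dots,z_{rp}(w))$ be the encoding map of a Reed--Solomon code over $F$ of dimension $\rho$ and length $rp$. Let $\theta$ be the least power of $p$ that exceeds $\Delta$. Define an injective map $\Phi:F^\rho\to F^\cI$ by
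\[
\Phi(w)=\big(z_1(w)^{\theta},\,z_2(w)^{\theta^2},\,\dots,\,z_{rp}(w)^{\theta^{rp}}\big).
\]

\item \textbf{An expander code.} Let $\cC_0$ be the code of Theorem~\ref{thm:hw} for input lists of size $L_0$. If its alphabet has size $q_0$, put $n_0=\lfloor\log_{q_0}|F^\rho|\rfloor$, and take $\cC_0$ to have length $An_0$. By a change of base, we identify strings of $n_0$ symbols with distinct elements of $F^\rho$.
\end{enumerate}

To encode a message, we first encode it with $\cC_0$ and cut the result into $A$ pieces $w_E\in F^\rho$, one for each anchor. Next, we solve a linear system to find $f\in\cL(k)$ with $J_E(f)=\Phi(w_E)$ for all $E$. The codeword is the folded word of $f$.

Distinct messages give distinct functions $f$. These give distinct codewords, because $k<Ns$. Since $k-2g\ge k/2$, the rate is at least
\begin{equation}\label{eq:rate}
(1-o(1))\,\frac{A\rho e}{2n}\ \ge\ (1-o(1))\,\frac{k}{2rp}\cdot\frac{r^2}{4}\cdot\frac1{2rg}\ =\ (1-o(1))\,\frac R{16},
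\end{equation}
which is at least $R/20$ for large $\mu$.

\begin{remark}
We have not tried to optimize constants. The output list size and the leading constant in the running time grow very quickly with $p$, because they come from elimination and from Theorem~\ref{thm:hw}. The codes need not be linear.
\end{remark}

\subsection{Binary codes}\label{ssec:binary}

\begin{theorem}\label{thm:binary}
For every small enough $\eps>0$, there are explicit families of binary codes
\begin{enumerate}
\item of rate $\Omega(\eps^3\log(1/\eps))$, list decodable from a $1/2-\eps$ fraction of errors;
\item of rate $\Omega(\eps^2\log(1/\eps))$, list decodable from a $1-2\eps$ fraction of erasures.
\end{enumerate}
In both cases the list size is $O_\eps(1)$. At block length $N'$, the decoder runs in time $O_\eps((N')^{O(1)})$.
\end{theorem}

\begin{proof}
We prove the two parts together. Choose an absolute constant $C_2\ge1$ so that
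\begin{equation}\label{eq:C2}
6\exp(-C_22^i/2)\le c_116^{-i}/512\qquad\text{for all integers }i\ge0,
\end{equation}
and then an absolute constant $C_1$ with $c_1C_1^2/512\ge32C_2$. Let $p$ be a prime between $C_1/\eps$ and $2C_1/\eps$, let $s=\lceil\log_2(16/\eps)\rceil$, and let $\Sigma=\F_q^s$. The outer code is the one from Corollary~\ref{cor:dense}. The inner code has length
\[
b=\lceil C_2s/\eps^2\rceil\ \text{ for errors},\qquad b=\lceil C_2s/\eps\rceil\ \text{ for erasures}.
\]
The overall rate is at least $\frac1{5p}\cdot\frac{s\log_2q}{b}$, which has the claimed order in each case.

For integers $0\le i\le\log_2(1/\eps)$, define
\[
\beta_i=2^i\eps,\qquad \alpha_i=\tfrac1{16}\max\{4^{-i},\eps\},\qquad \ell_i=\max\big\{6|\Sigma|\exp(-C_22^is/2),\ 2b\big\}.
\]
Let $u\in\{\pm1\}^b$, and let $y$ be a received block. For errors, the \emph{score} of $u$ against $y$ is $\langle u,y\rangle/b$. For erasures, it is the fraction of unerased positions of $y$ if $u$ agrees with all of them, and $0$ otherwise. Lemma~\ref{lem:inner} in Appendix~\ref{app:inner} gives an injective map $\phi:\Sigma\to\{\pm1\}^b$ such that, for every $y$ and $i$, at most $\ell_i$ inner codewords have score at least $\beta_i$ against $y$. This is our inner code. It has constant size, so we can find it by exhaustive search.

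The decoder tries every $i$. In each block, it lists the symbols whose inner codewords have score at least $\beta_i$. It then runs list recovery with agreement $\alpha_i$. At the end it keeps the candidates whose binary encodings are within the decoding radius.

We first check that Corollary~\ref{cor:dense} applies. Since $\alpha_i\ge\eps/16\ge2^{-s}$, it suffices to show that $\ell_i\le(c_1\alpha_i^2q/2)^s$. From $\alpha_i\ge4^{-i}/16$ and~\eqref{eq:C2}, we get
\[
(c_1\alpha_i^2q/2)^s\ge|\Sigma|\,(c_116^{-i}/512)^s\ge6|\Sigma|\exp(-C_22^is/2).
\]
From $\alpha_i\ge\eps/16$ and $p\ge C_1/\eps$, we get
\[
(c_1\alpha_i^2q/2)^s\ge(32C_2)^s\ge4C_2\cdot2^s\cdot4^s\ge4C_2s/\eps^2\ge2b.
\]

Next we check that every codeword within the decoding radius is found. In both models, the average score of its blocks is at least $2\eps$. Every number $\gamma\le1$ satisfies $\gamma\le\eps+\sum_i\beta_i\mathbf 1[\gamma\ge\beta_i]$. Suppose that, for every $i$, less than an $\alpha_i$ fraction of the blocks had score at least $\beta_i$. Then the average score would be at most
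\[
\eps+\sum_i\beta_i\alpha_i\le\eps+\frac1{16}\sum_i\big(2^{-i}\eps+\beta_i\eps\big)\le\eps+\frac{4\eps}{16}<2\eps,
\]
a contradiction. So some call to list recovery finds the codeword. There are $O(\log(1/\eps))$ calls, and each returns $O_\eps(1)$ candidates.
\end{proof}

\section{Recovery procedure and proof of Theorem~\ref{thm:main}}

The recovery procedure is given in Algorithm~\ref{alg:main}. It has three steps.
\begin{enumerate}
\item In Section~\ref{ssec:interp}, we interpolate one equation $Q[f]=0$ that holds for every $f\in\cL(k)$ with enough agreement.
\item In Section~\ref{ssec:relations}, we shift and differentiate this equation. This gives a relation of bounded degree among any $rp-\rho+1$ of the functions $\partial^j\sigma^if$.
\item In Section~\ref{ssec:together}, we show that these relations leave a bounded number of allowed jets at each anchor, and we use $\cC_0$ to combine them.
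\end{enumerate}
Figure~\ref{fig:notation} collects the notation.

\begin{figure}
\centering\small
\begin{tabular}{|c|l|}
\hline
$p,\ q,\ r$ & The characteristic, the field size $p^2$, and the order $p-1$ of $\sigma$\\
$g,\ n$ & The genus bound $p^\mu$, and the number $rg$ of evaluation places\\
$k,\ R$ & The degree $ag$ of the message functions, and the ratio $a/p$\\
$s,\ N$ & The folding parameter and the block length\\
$t=\tau g$ & A lower bound on the number of places in agreeing blocks\\
$d,\ m$ & The number of hidden derivatives, and the multiplicity\\
$\rho$ & The number $r^2/4$ of independent equations obtained from one equation\\
$D,\ \Delta,\ L_0$ & Bounds on $\deg Q$, on the degrees of the relations, and on the lists at the anchors\\
\hline
\end{tabular}
\caption{Notation used in the proof of Theorem~\ref{thm:main}.}
\label{fig:notation}
\end{figure}

\subsection{Interpolation with hidden derivatives}\label{ssec:interp}

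Fix $\alpha$ and $\ell$ that satisfy~\eqref{eq:main} with $c=\exp(-17)/48$, and fix input lists of size at most $\ell$. Set
\[
\tau=\lceil\alpha p/2\rceil,\qquad t=\tau g,\qquad d=\lfloor\tau/2\rfloor,\qquad u=k/t=a/\tau.
\]
Since $\alpha p\ge64$, inequality~\eqref{eq:length} gives $t\le\alpha Ns$. We also have
\begin{equation}\label{eq:params}
u\le2R/\alpha\le1/8,\qquad 2dg\le t,\qquad d\le(p+1)/4.
\end{equation}

\begin{lemma}\label{lem:interp}
There is a constant $D=O_p(1)$ with the following property. We can efficiently find a nonzero $Q\in K[Z]$ of degree at most $D$, with small coefficients, such that
\begin{enumerate}
\item $Q$ involves only the variables $Z_{ij}$ with $i<2s$ and $j\le d$;
\item $Q[f]=0$ for every $f\in\cL(k)$ whose folded word lies in at least $\alpha N$ of the lists.
\end{enumerate}
\end{lemma}

\begin{proof}
We work with the $\nu=2s(d+1)$ variables $Y_{ij}=h^jZ_{ij}$, for $i<2s$ and $j\le d$. Give $Y_{ij}$ the \emph{weight} $j+u$. Let $H_d=\sum_{j=1}^d1/j$. For a large integer $m$, put
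\[
z=4(2+uH_d),\qquad M=\frac{m\nu}{zs}.
\]
For a vector $\bc=(c_{ij})$ of nonnegative integers, define
\[
\wt(\bc)=\sum_{i,j}(j+u)c_{ij},\qquad \pole(\bc)=\sum_{i,j}(k+2jg)c_{ij}.
\]
Let $\Gamma$ be the set of all $\bc$ with $\wt(\bc)\le M$. We look for $Q$ of the form
\[
Q=\sum_{\bc\in\Gamma}Q_\bc\,Y^\bc,\qquad Q_\bc\in\cL\big(mt-1-\pole(\bc)\big).
\]
By Lemma~\ref{lem:deriv}, any such $Q$ satisfies
\begin{equation}\label{eq:poles}
Q[f]\in\cL(mt-1)\qquad\text{for all }f\in\cL(k).
\end{equation}
In this proof, $o(1)$ refers to $m\to\infty$ with $p,a,s,\tau$ fixed. Neither $\Gamma$ nor $\pole(\bc)/t$ depends on $\mu$, so the estimates below are uniform in $\mu$.

\medskip\noindent\emph{Counting unknowns.} The set $\Gamma$ consists of the lattice points in a dilated simplex of dimension $\nu$. Writing $\Pi=\prod_{i,j}(j+u)$, we have
\begin{equation}\label{eq:Gamma}
|\Gamma|=(1+o(1))\,\frac{M^\nu}{\nu!\,\Pi}.
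\end{equation}
By the formula for the centroid of a simplex, the average of $c_{ij}$ over $\Gamma$ is $(1+o(1))\frac{M}{(\nu+1)(j+u)}$. By~\eqref{eq:params},
\[
\sum_{j=0}^d\frac{k+2jg}{j+u}\le\frac ku+kH_d+2dg\le t(2+uH_d)=\frac{tz}4.
\]
So the average of $\pole(\bc)$ over $\Gamma$ is at most
\[
(1+o(1))\,\frac M{\nu+1}\cdot2s\cdot\frac{tz}4=(1+o(1))\,\frac{\nu}{\nu+1}\cdot\frac{mt}2,
\]
which is at most $mt/2$ for large $m$. By Riemann's inequality, the space of all possible $Q$ has $\F_q$-dimension at least
\begin{equation}\label{eq:unknowns}
\sum_{\bc\in\Gamma}\big(mt-\pole(\bc)-g\big)\ge|\Gamma|\,(mt/2-g)\ge|\Gamma|\,mt/3.
\end{equation}

\medskip\noindent\emph{The local conditions.} Consider a block with first place $P$, an element $(y_0,\dots,y_{s-1})$ of its list, and an offset $0\le\omega<s$. Let $P'=P^{(-\omega)}$ and $T=x-x(P')$. If the symbol of $f$ on this block is $(y_0,\dots,y_{s-1})$, then
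\begin{equation}\label{eq:agree}
(\sigma^{\omega+i}f)(P')=y_i\qquad\text{for }0\le i<s.
\end{equation}
Expand the coefficients $Q_\bc$, and the unit $h$, as power series in $T$. Introduce new variables $U_0,\dots,U_{s-1}$ and substitute
\begin{equation}\label{eq:subst}
Y_{\omega+i,\,0}=y_i+U_i-\sum_{j=1}^d\frac{(-T)^j}{j!\,h^j}\,Y_{\omega+i,\,j}\qquad(0\le i<s).
\end{equation}
The result is a series in monomials $T^vU^\bb Y^{\bc'}$, where $\bc'$ is supported on the $\nu-s$ variables $Y_{ij}$ that remain. We require that
\begin{equation}\label{eq:cond}
\text{the coefficient of }T^vU^\bb Y^{\bc'}\text{ is zero whenever }v+(d+1)|\bb|<m.
\end{equation}
These are homogeneous $\F_q$-linear conditions on $Q$. We impose them for every block, list element and offset.

Suppose that $f\in\cL(k)$ satisfies~\eqref{eq:agree}, and evaluate at $Y_{ij}=h^j\partial^j\sigma^if$. These values are regular at $P'$. By Lemma~\ref{lem:deriv}, the values of the $U_i$ determined by~\eqref{eq:subst} are divisible by $T^{d+1}$. So~\eqref{eq:cond} implies that $Q[f]$ vanishes to order at least $m$ at $P'$.

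The places $P'$ are distinct as the block and the offset vary. If $f$ agrees with $\alpha N$ of the lists, then $Q[f]$ has at least $m\alpha Ns\ge mt$ zeros, counted with multiplicity. By~\eqref{eq:poles}, $Q[f]=0$.

\medskip\noindent\emph{Counting conditions.} The substitution~\eqref{eq:subst} can replace a variable of weight $u$ by one of weight $j+u$, but when it does, it also contributes a factor of $T^j$. Hence every monomial $T^vU^\bb Y^{\bc'}$ that occurs has $\wt(\bc')\le M+v$. For one block, list element and offset, the number of nontrivial conditions in~\eqref{eq:cond} is therefore at most
\begin{multline*}
\#\{(v,\bb):v+(d+1)|\bb|<m\}\cdot\#\{\bc':\wt(\bc')\le M+m\}\\
=(1+o(1))\,\frac{m^{s+1}}{(s+1)!\,(d+1)^s}\cdot\frac{u^s(M+m)^{\nu-s}}{(\nu-s)!\,\Pi}.
\end{multline*}
We divide by~\eqref{eq:Gamma}, and use $\nu!/(\nu-s)!\le\nu^s$ and $(1+m/M)^{\nu-s}\le\exp(m\nu/M)$. Since $m\nu/M=zs$, the quotient is at most
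\[
(1+o(1))\,\frac{m}{(s+1)!}\left(\frac{zsu\exp(z)}{d+1}\right)^s.
\]
As $s^s/(s+1)!\le\exp(s)/2$, this is at most $m\eta^s$ for large $m$, where
\[
\eta=\frac{uz\exp(z+1)}{d+1}.
\]
There are at most $Ns\ell\le n\ell$ choices of block, list element and offset. So the total number of conditions is at most $n\ell m\eta^s|\Gamma|$. We have $t/n=\tau/r>\alpha/2$. By~\eqref{eq:unknowns}, a nonzero solution $Q$ exists provided that
\begin{equation}\label{eq:suffices}
\ell\le\frac\alpha6\,\eta^{-s}.
\end{equation}

It remains to derive~\eqref{eq:suffices} from~\eqref{eq:main}. We have $z\exp(z+1)\le\exp(2z)$ and $H_d\le1+\ln(\alpha p)$. By~\eqref{eq:params},
\[
2z=16+8uH_d\le17+\frac{16R}\alpha\ln(\alpha p),\qquad \frac{d+1}u\ge\frac{\tau^2}{2a}\ge\frac18\cdot\frac\alpha R\cdot\alpha p.
\]
Hence $1/\eta\ge6c\cdot\frac\alpha R\cdot(\alpha p)^{1-16R/\alpha}$, and~\eqref{eq:suffices} follows.

For each $p$ there are finitely many choices of $a$, $s$ and $\tau$. So $m$, $|\Gamma|$ and $\deg Q\le M/u$ are all $O_p(1)$. The linear system has $O_p(n)$ unknowns and equations, and we solve it by Gaussian elimination.
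\end{proof}

\subsection{From one equation to many}\label{ssec:relations}

We would like to differentiate the equation $Q[f]=0$ to get further independent equations. This works when the gradient of $Q$ does not vanish at $f$. As in the decoding of multiplicity codes~\cite{Kop15}, we arrange this by passing to partial derivatives of $Q$. The degree of $Q$ may exceed $p$, so we must also deal with $p$-th powers. For $G\in K[Z]$, let $\nabla G[f]\in K^\cI$ be the vector of partial derivatives of $G$ with respect to the $Z_{ij}$, evaluated at $f$.

\begin{lemma}\label{lem:nonsingular}
Let $Q\in K[Z]$ be nonzero, with degree $O_p(1)$ and small coefficients. We can efficiently find a set $\cG(Q)$ of at most $\deg Q$ polynomials such that, whenever $f\in K$ and $Q[f]=0$, some $G\in\cG(Q)$ has $G[f]=0$ and $\nabla G[f]\ne0$. These polynomials have small coefficients and degree at most $\deg Q$, and they involve only variables that occur in $Q$.
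\end{lemma}

\begin{proof}
We use induction on the degree. If $Q$ is a nonzero constant, take $\cG(Q)=\emptyset$.

Suppose that some partial derivative $Q'$ of $Q$ is a nonzero polynomial. Take $\cG(Q)=\{Q\}\cup\cG(Q')$. This works because $\nabla Q[f]=0$ implies $Q'[f]=0$.

Otherwise every exponent in $Q$ is a multiple of $p$. Expanding each coefficient in the basis $1,x,\dots,x^{p-1}$ of $K$ over $K^p$, we get $Q=\sum_{v<p}x^vQ_v^p$, where $Q_v\in K[Z]$ has degree at most $(\deg Q)/p$. By independence of this basis, $Q[f]=0$ implies $Q_v[f]=0$ for every $v$. Choose a nonzero $Q_v$ and take $\cG(Q)=\cG(Q_v)$.
\end{proof}

Extend $\sigma$ to a ring automorphism of $K[Z]$, and $\partial$ to a derivation of $K[Z]$, by setting
\[
\sigma Z_{ij}=\lambda^{-j}Z_{i+1,j},\qquad \partial Z_{ij}=Z_{i,j+1}.
\]
Here the first index is read modulo $r$, and $Z_{i,p}$ means $0$. Neither operation raises the degree. For all $G\in K[Z]$ and $f\in K$, we have
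\begin{equation}\label{eq:commute}
(\sigma G)[f]=\sigma(G[f]),\qquad(\partial G)[f]=\partial(G[f]),
\end{equation}
since these identities hold for constants and for single variables.

\begin{lemma}\label{lem:rank}
Suppose that $G$ involves only the variables $Z_{ij}$ with $i<2s$ and $j\le d$, and that $G[f]=0$ and $\nabla G[f]\ne0$. Then the $\rho$ polynomials $\sigma^{i'}\partial^{j'}G$, for $0\le i',j'<r/2$, all vanish at $f$, and their gradients at $f$ are linearly independent over $K$.
\end{lemma}

\begin{proof}
They vanish by~\eqref{eq:commute}. Order $\cI$ lexicographically, comparing $i$ first. The \emph{leading index} of a nonzero vector in $K^\cI$ is the largest index at which it is nonzero.

Let $G'$ be any polynomial, with $\nabla G'[f]=(\gamma_{ij})$, and put $\gamma_{i,-1}=0$. The chain rule and~\eqref{eq:commute} give
\[
\big(\nabla(\partial G')[f]\big)_{ij}=\partial\gamma_{ij}+\gamma_{i,j-1},\qquad \big(\nabla(\sigma G')[f]\big)_{i+1,j}=\lambda^{-j}\sigma(\gamma_{ij}).
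\]
Suppose the leading index of $(\gamma_{ij})$ is $(i,j)$. If $j+1<p$, then applying $\partial$ moves it to $(i,j+1)$. If $i+1<r$, then applying $\sigma$ moves it to $(i+1,j)$.

Let $(i_0,j_0)$ be the leading index of $\nabla G[f]$. Since $i_0<2s\le p/4$ and $j_0\le(p+1)/4$, we have $i_0+i'<r$ and $j_0+j'<p$ throughout the stated range. So the gradient of $\sigma^{i'}\partial^{j'}G$ at $f$ has leading index $(i_0+i',j_0+j')$. Vectors with distinct leading indices are independent.
\end{proof}

\begin{lemma}\label{lem:relations}
There is a constant $\Delta=O_p(1)$ with the following property. Let $Q$ be as in Lemma~\ref{lem:interp}, and let $B\subseteq\cI$ have size $rp-\rho+1$. We can efficiently find a nonzero $\Psi_B\in K[Z_B]$ of degree at most $\Delta$, with small coefficients, such that $\Psi_B[f]=0$ for every $f\in K$ with $Q[f]=0$.
\end{lemma}

\begin{proof}
Fix $G\in\cG(Q)$, and let $\Lambda\in K[Z]$ be any $\rho\times\rho$ minor of the Jacobian matrix of the polynomials in Lemma~\ref{lem:rank}. With a new variable $W$, consider the ideal
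\[
J_{G,\Lambda}=\big(\sigma^{i'}\partial^{j'}G:0\le i',j'<r/2\big)+(1-W\Lambda)\ \subseteq\ K[Z,W].
\]
At every zero of this ideal over the algebraic closure of $K$, we have $\Lambda\ne0$. Only the last generator involves $W$, and its $W$-derivative is $-\Lambda$. So the Jacobian of the generators has rank $\rho+1$ at every zero. It follows that the zero set is empty or has dimension at most $rp-\rho<|B|$. By Fact~\ref{fact:elim}, we can find a nonzero polynomial in $J_{G,\Lambda}\cap K[Z_B]$ of degree $O_p(1)$, with $O_p(1)$ operations in $K$.

Let $\Psi_B$ be the product of these polynomials over the $O_p(1)$ pairs $(G,\Lambda)$. Suppose that $Q[f]=0$. By Lemmas~\ref{lem:nonsingular} and~\ref{lem:rank}, there is a pair for which all of the $\sigma^{i'}\partial^{j'}G$ vanish at $f$ and $\Lambda[f]\ne0$. Then $Z_{ij}=\partial^j\sigma^if$, $W=1/\Lambda[f]$ is a zero of $J_{G,\Lambda}$. Hence $\Psi_B[f]=0$.
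\end{proof}

\subsection{Turning equations into a list of codewords}\label{ssec:together}

So far we have used only that $f\in\cL(k)$. In particular, $\Delta$ does not depend on the map $\Phi$ or on the code $\cC_0$. We now use the restriction on the jets. The idea of raising coordinates to widely separated powers goes back to~\cite{PV05}, and its combination with an MDS code to~\cite{DL12,DKL14,GWX16}.

\begin{lemma}\label{lem:evasive}
There is a constant $L_0=O_p(1)$ with the following property. For each $B\subseteq\cI$ of size $rp-\rho+1$, let $\psi_B\in F[Z_B]$ be nonzero of degree at most $\Delta$. Then at most $L_0$ vectors $w\in F^\rho$ satisfy $\psi_B(\Phi(w))=0$ for all $B$, and we can find them efficiently.
\end{lemma}

\begin{proof}
As in the construction, we number the variables from $1$ to $rp$. Substitute $Z_i=z_i^{\theta^i}$ in $\psi_B$, treating the $z_i$ as independent variables. Every exponent in $\psi_B$ is less than $\theta$. By uniqueness of base-$\theta$ expansions, distinct monomials of $\psi_B$ become monomials of distinct total degrees. So the result has exactly one monomial of top degree, and this monomial involves only variables $z_i$ with $i\in B$. Homogenize with a new variable $w_0$, and then substitute the linear forms $z_i=z_i(w)$. Call the resulting form $\psi_B^*(w_0,w)$.

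Let $X$ be the common zero set of the forms $\psi_B^*$ in projective $\rho$-space over the algebraic closure of $F$. We claim that $X$ has no point with $w_0=0$. A Reed--Solomon code keeps its distance over any extension field. So if $w\ne0$, there is a set $B$ of size $rp-\rho+1$ with $z_i(w)\ne0$ for all $i\in B$. For this $B$, the value $\psi_B^*(0,w)$ is a nonzero constant times a product of powers of these $z_i(w)$. It is nonzero, which proves the claim.

A projective variety that misses a hyperplane is finite. So the system $\psi_B(\Phi(w))=0$ has finitely many solutions over the algebraic closure. It consists of $O_p(1)$ equations of degree $O_p(1)$ in $\rho$ variables. For each coordinate of $w$, Fact~\ref{fact:elim} gives a nonzero univariate polynomial of degree $O_p(1)$ that vanishes on every solution. We find the roots of these polynomials by trying all elements of $F$, and then test the $O_p(1)$ combinations.
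\end{proof}

\begin{algorithm}[t]
\KwIn{An agreement $\alpha$, and lists $S_1,\dots,S_N\subseteq\F_q^s$ of size at most $\ell$, satisfying~\eqref{eq:main}.}
\KwOut{All codewords of $\cC$ that lie in at least $\alpha N$ of the lists.}
Interpolate $Q$ as in Lemma~\ref{lem:interp}.

For each $B\subseteq\cI$ of size $rp-\rho+1$, compute $\Psi_B$ as in Lemma~\ref{lem:relations}.

\For{each anchor $E$}{
For each $B$, divide $\Psi_B$ by a coefficient of least valuation at $E$, and reduce at $E$ to get $\psi_{B,E}\in F[Z_B]$.

Use Lemma~\ref{lem:evasive} to find the set $\mathcal W_E$ of all $w\in F^\rho$ with $\psi_{B,E}(\Phi(w))=0$ for every $B$.

For each of the $n_0$ positions of $\cC_0$ stored at $E$, list the symbols that the elements of $\mathcal W_E$ give at that position, ignoring elements that represent no string.
}
Run the list recovery algorithm of $\cC_0$ on these lists.

Encode the resulting messages with $\cC$, and return the codewords that lie in at least $\alpha N$ of the input lists.
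\caption{List recovery from dense lists}\label{alg:main}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We fix $D$, $\Delta$, $\theta$, $L_0$ and $\cC_0$, in this order. None of them depends on $\alpha$ or $\ell$. The code of Section~\ref{ssec:construction} is then explicit, and it has rate at least $R/20$ by~\eqref{eq:rate}.

To see that Algorithm~\ref{alg:main} is correct, take a codeword that lies in at least $\alpha N$ of the lists. Let $f$ be its function, and let $(w_E)_E$ be the corresponding codeword of $\cC_0$. Lemma~\ref{lem:interp} gives $Q[f]=0$, and so Lemma~\ref{lem:relations} gives $\Psi_B[f]=0$ for every $B$.

Fix an anchor $E$. After the division, the coefficients of $\Psi_B$ are regular at $E$ and one of them equals $1$. So $\psi_{B,E}$ is nonzero. The functions $\partial^j\sigma^if$ are also regular at $E$. Reducing the identity $\Psi_B[f]=0$ at $E$, we get
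\[
\psi_{B,E}(\Phi(w_E))=\psi_{B,E}(J_E(f))=0.
\]
Thus $w_E\in\mathcal W_E$, and $|\mathcal W_E|\le L_0$ by Lemma~\ref{lem:evasive}. The lists passed to $\cC_0$ have size at most $L_0$, and each of them contains the correct symbol. By Theorem~\ref{thm:hw}, the recovery algorithm of $\cC_0$ returns $O_p(1)$ messages, and ours is among them.

Finally, there are at most $n$ anchors, and every step is efficient. Since $n=O_p(N)$, the total time is $O_p(N^{O(1)})$.
\end{proof}

\section{Conclusion and open questions}

We have shown that $\eps^3$ is not the limit for polynomial-time list decoding of binary codes. The improvement comes from an outer code that can use the very weak information left by an inner code far above capacity.

The main open question is to improve the exponent. Our decoder needs a constant number of bits of information about each field element. A field element carries only $O(\log(1/\eps))$ bits, because the outer rate $q^{-1/2}$ has to be about $\eps$. The ratio of these two quantities is our gain. A polynomial gain would follow from an outer code of rate $\Omega(\eps)$ with a similar guarantee for lists of size $|\Sigma|^{1-\eps^{\Omega(1)}}$. Better curves will not supply one in our framework, since the tower we use already meets the Drinfeld--Vl\u{a}du\c{t} bound.

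A second question is whether rate $\omega(\eps^3)$ is possible in linear time, in the spirit of~\cite{HW15}. Our interpolation step is global, and we do not know how to replace it by local decoding on an expander. Finally, it would be good to have linear binary codes with our parameters, and to bring the list size down to $\mathrm{poly}(1/\eps)$.

\begin{thebibliography}{BCPZZ26}
\small
\bibitem[BCPZZ26]{BCPZZ26} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z. Zheng. Algorithmic list decoding of Reed--Solomon codes up to capacity. arXiv:2609.08005, 2026.
\bibitem[BDT20]{BDT20} A.~Ben-Aroya, D.~Doron, and A.~Ta-Shma. Near-optimal erasure list-decodable codes. In \emph{CCC}, 2020.
\bibitem[CLO15]{CLO15} D.~Cox, J.~Little, and D.~O'Shea. \emph{Ideals, Varieties, and Algorithms}. Springer, 4th edition, 2015.
\bibitem[DKL14]{DKL14} Z.~Dvir, J.~Koll\'ar, and S.~Lovett. Variety evasive sets. \emph{Computational Complexity}, 23, 2014.
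\bibitem[DL12]{DL12} Z.~Dvir and S.~Lovett. Subspace evasive sets. In \emph{STOC}, 2012.
\bibitem[Dub90]{Dub90} T.~Dub\'e. The structure of polynomial ideals and Gr\"obner bases. \emph{SIAM J. Comput.}, 19, 1990.
\bibitem[GHSZ02]{GHSZ02} V.~Guruswami, J.~H{\aa}stad, M.~Sudan, and D.~Zuckerman. Combinatorial bounds for list decoding. \emph{IEEE Trans. Inform. Theory}, 48, 2002.
\bibitem[GP08]{GP08} V.~Guruswami and A.~Patthak. Correlated algebraic-geometric codes: improved list decoding over bounded alphabets. \emph{Math. Comp.}, 77, 2008.
\bibitem[GR08]{GR08} V.~Guruswami and A.~Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. \emph{IEEE Trans. Inform. Theory}, 54, 2008. Preliminary version in \emph{STOC}, 2006.
\bibitem[GR09]{GR09} V.~Guruswami and A.~Rudra. Better binary list decodable codes via multilevel concatenation. \emph{IEEE Trans. Inform. Theory}, 55, 2009.
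\bibitem[GS96]{GS96} A.~Garcia and H.~Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. \emph{J. Number Theory}, 61, 1996.
\bibitem[Gur03]{Gur03} V.~Guruswami. List decoding from erasures: bounds and code constructions. \emph{IEEE Trans. Inform. Theory}, 49, 2003.
\bibitem[GWX16]{GWX16} V.~Guruswami, C.~Wang, and C.~Xing. Explicit list-decodable rank-metric and subspace codes via subspace designs. \emph{IEEE Trans. Inform. Theory}, 62, 2016.
\bibitem[GX12]{GX12} V.~Guruswami and C.~Xing. Folded codes from function field towers and improved optimal rate list decoding. In \emph{STOC}, 2012.
\bibitem[HKS26]{HKS26} P.~Harsha, M.~Kumar, and R.~Saptharishi. Reed--Solomon codes at capacity: algorithmic list-decoding and proximity gaps. arXiv:2610.08610, 2026.
\bibitem[HW15]{HW15} B.~Hemenway and M.~Wootters. Linear-time list recovery of high-rate expander codes. In \emph{ICALP}, 2015.
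\bibitem[Jer26]{Jer26} F.~G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed--Solomon codes. arXiv:2609.05870, 2026.
\bibitem[Kop15]{Kop15} S.~Kopparty. List-decoding multiplicity codes. \emph{Theory of Computing}, 11, 2015.
\bibitem[KR26]{KR26} M.~Kumar and N.~Ron-Zewi. Advances in list decoding of polynomial codes. arXiv:2603.03841, 2026.
\bibitem[LPS88]{LPS88} A.~Lubotzky, R.~Phillips, and P.~Sarnak. Ramanujan graphs. \emph{Combinatorica}, 8, 1988.
\bibitem[PV05]{PV05} F.~Parvaresh and A.~Vardy. Correcting errors beyond the Guruswami--Sudan radius in polynomial time. In \emph{FOCS}, 2005.
\bibitem[RR23]{RR23} S.~Richelson and S.~Roy. Gilbert and Varshamov meet Johnson: list-decoding explicit nearly-optimal binary codes. In \emph{FOCS}, 2023.
\bibitem[SAKSD01]{SAKSD01} K.~Shum, I.~Aleshnikov, P.~V. Kumar, H.~Stichtenoth, and V.~Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound. \emph{IEEE Trans. Inform. Theory}, 47, 2001.
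\bibitem[ST25]{ST25} S.~Srivastava and M.~Tulsiani. List decoding expander-based codes up to capacity in near-linear time. arXiv:2504.20333, 2025.
\bibitem[Sti09]{Sti09} H.~Stichtenoth. \emph{Algebraic Function Fields and Codes}. Springer, 2nd edition, 2009.
\bibitem[TS17]{TS17} A.~Ta-Shma. Explicit, almost optimal, epsilon-balanced codes. In \emph{STOC}, 2017.
\end{thebibliography}

\appendix

\section{Computing in the tower}\label{app:compute}

A basis of $\cL(k')$, written in terms of $x_1,\dots,x_\mu$, can be computed in time polynomial in $n$ and $k'$~\cite{SAKSD01}. A place that does not lie over $\Omega_0\cup\{\infty\}$ is given by a solution of~\eqref{eq:tower} in a finite field. Hensel lifting expands the $x_i$ at such a place to any polynomial precision. This gives the valuation and the expansion of any small element there.

A function in $\cL(k')$ is determined by the first $k'+1$ terms of its expansion at one evaluation place. So products, and the maps $\sigma$ and $h\partial$, can be computed in these bases by linear algebra. By Lemma~\ref{lem:deriv}, the field operations, $\sigma$ and $\partial$ take small elements to small elements.

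Lemma~\ref{lem:nonsingular} also needs the decomposition $f=\sum_{v<p}x^vf_v^p$ of a small element $f$. The term $x^vf_v^p$ is the component of $f$ in the eigenspace of $x\partial$ with eigenvalue $v$, so it is obtained by applying a fixed polynomial in $x\partial$. Suppose that $f_v^p=f'/f''$ with $f',f''\in\cL(k')$. Then $f'(f'')^{p-1}$ is the $p$-th power of $f_vf''\in\cL(k')$, which we find by solving a linear system over $\F_p$.

Each coefficient in Section~\ref{ssec:relations} is obtained by $O_p(1)$ of these operations, so it is small. It remains to construct the anchors.

\begin{lemma}\label{lem:anchors}
For large $\mu$, we can efficiently find $A=\lfloor(k-2g)/(rpe)\rfloor$ places $E$ of degree $e$ with the following properties. For $f\in\cL(k)$, every $\partial^j\sigma^if$ is regular at every $E$. The map $f\mapsto(J_E(f))_E$ from $\cL(k)$ to $(F^\cI)^A$ is onto.
\end{lemma}

\begin{proof}
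By the Hasse--Weil bound, the curve has at least $q^e-2gq^{e/2}$ points over $F$. At most $(q+1)p^{\mu-1}$ of them have $x\in\F_q\cup\{\infty\}$. Since $q^e\ge n^4$, at least $q^e/2$ points remain. We can list them efficiently, by trying each $x_1\in F\setminus\F_q$ and solving~\eqref{eq:tower} one level at a time. As $e$ is prime, each of these points lies on a place $E$ of degree $e$.

The $r$ places $\sigma^iE$ are distinct. Indeed, suppose that $\sigma^iE=E$, and let $\xi=x(E)$. Then $\xi^{q^j}=\lambda^i\xi$ for some $j$. Iterating $e$ times gives $\lambda^{ie}=1$. Since $e>p$ is prime, $r$ divides $i$. So the places fall into at least $q^e/(2er)\ge A$ orbits of size $r$. We take one place from each of $A$ orbits.

An anchor $E$ is unramified over $\F_q(x)$ and is not a pole of $x$. So $\partial$ preserves regularity at $E$. It lowers the valuation at $E$ by at most one, and by exactly one when the valuation is not a multiple of $p$. It follows that $J_E(f)=0$ if and only if $f$ vanishes to order at least $p$ at all $r$ places in the orbit of $E$. The kernel of our map is therefore the Riemann--Roch space of a divisor of degree $k-Arpe\ge2g$. By the Riemann--Roch theorem, it has codimension exactly $Arpe$ in $\cL(k)$. This is the $\F_q$-dimension of $(F^\cI)^A$.
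\end{proof}

\section{The inner codes}\label{app:inner}

We use the notation from the proof of Theorem~\ref{thm:binary}.

\begin{lemma}\label{lem:inner}
For small enough $\eps$, in each of the two noise models, there is an injective map $\phi:\Sigma\to\{\pm1\}^b$ such that, for every received block $y$ and every $i$, at most $\ell_i$ inner codewords have score at least $\beta_i$ against $y$.
\end{lemma}

\begin{proof}
Choose the values of $\phi$ independently and uniformly at random, and fix $y$ and $i$. For errors, Hoeffding's inequality shows that a uniform word has score at least $\beta_i$ with probability at most $\exp(-\beta_i^2b/2)\le\exp(-C_24^is/2)$. For erasures, this probability is at most $2^{-\beta_ib}\le2^{-C_22^is}$. In both cases it is at most $\exp(-C_22^is/2)$.

The number $X$ of symbols with score at least $\beta_i$ is thus a sum of independent indicators with $\mathbb E X\le\ell_i/6$. The Chernoff bound gives $\Pr[X\ge\ell_i]\le2^{-\ell_i}\le4^{-b}$. There are at most $3^b$ received blocks and at most $b$ values of $i$. So the bound on the lists fails with probability at most $b(3/4)^b$. Injectivity fails with probability at most $|\Sigma|^22^{-b}$. We have $\log|\Sigma|=O(\log^2(1/\eps))$ and $b\ge1/\eps$, so both probabilities are less than $1/2$ for small $\eps$.
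\end{proof}

\end{document}
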